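\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\W}{{\textstyle\bigwedge}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\vol}{\operatorname{vol}}
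\newcommand{\GL}{\operatorname{GL}}

\title[]{The Hodge Conjecture for Affine Manifolds with Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study tropical cycles on compact integral affine manifolds with
singularities, which are the tropical limits of Calabi-Yau manifolds. We
prove the tropical Hodge conjecture when the singularities are simple in the
sense of Gross and Siebert: every rational class of type $(p,p)$ which is
killed by the eigenwave is the class of a tropical cycle. This holds in all
dimensions and degrees and needs no polarisation. The proof reduces the
conjecture to a bound on local cohomology. In dimension at most three
simplicity is not needed, but we give a counterexample in dimension four
whose singularities are not simple. As applications we obtain a moving lemma
and a formula for the number of independent cycles on a given triangulation.
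\end{abstract}

\maketitle

\section*{Introduction}
A tropical homology class of type $(p,p)$ can be pictured as a polyhedron of
dimension $p$ with a $p$-vector attached to each facet. It comes from a
tropical cycle if the polyhedron can be straightened so that each $p$-vector
is tangent to the facet which carries it. Mikhalkin and Zharkov \cite{MZ}
showed that such a class is killed by an operator called the eigenwave, which
plays the part of the logarithm of monodromy. The tropical Hodge conjecture is
the converse. It goes back to Kontsevich, who proposed to test the classical
Hodge conjecture by passing to a maximally degenerate limit (see \cite{Zh}).

For smooth tropical varieties the case of divisors is due to Jell, Rau and
Shaw \cite{JRS}. Amini and Piquerez \cite{AP2} proved the conjecture in all
degrees for smooth projective tropical varieties with a rational
triangulation, using their Hodge theory \cite{AP1} and a Clemens-Schmid
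sequence. The limit of a degenerating family of Calabi-Yau manifolds is a
space of a different sort. It is a manifold $B$ whose integral affine
structure is singular in codimension two. Gross and Siebert \cite{GS1}
singled out the class of simple singularities. Under a unimodularity
hypothesis they showed in \cite{GS2} that the cohomology of $B$ gives the
Hodge groups of the degeneration and that the radiance obstruction gives the
monodromy. Cycles on $B$ which need not be straight have been studied by
Ruddat and Siebert \cite{RS} and Ruddat \cite{Ru}. For those $B$ which come
from complete intersections in toric varieties, Yamamoto \cite{Ya} compared
the cohomology with that of a tropical variety which contracts onto $B$. As
far as we know, the existence of straight cycles on a general $B$ has remained
open. The difficulty is that $B$ is not locally a matroid fan, and the forms
which are invariant near a singular point are not generated by 1-forms.

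In this paper we settle the question for all $B$ with simple singularities.
This is Theorem~\ref{t:simple}. We work with rational coefficients and, as in
\cite{GS1}, the translations in the atlas are rational. The method is local
and makes no use of duality or of the Hard Lefschetz Theorem. In
section~\ref{s:straight} we prove a straightening result for chains with
coefficients in modules over exterior algebras. In section~\ref{s:depth} we
deduce the conjecture from a depth condition, and we show that for curves and
divisors the condition can be dropped. The condition is verified for simple
singularities in section~\ref{s:simple}. Theorem~\ref{t:counter} shows that
the conjecture can fail without it for surfaces in a four-fold. Two
applications are given in section~\ref{s:applics}.

\begin{notation}
Sheaves and vector spaces are over $\Q$, and $V_\R=V\otimes\R$. We identify a
simplex $\sigma$ of a simplicial complex with its set of vertices, so that
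$|\sigma|=\dim\sigma+1$. Its open star is $U_\sigma$ and its link is
$\lk\sigma$. If a sheaf $\cL$ is constant on each open simplex then we put
$\cL(\sigma)=\Gamma(U_\sigma,\cL)$. The cochain complex
$\bigoplus_\sigma\cL(\sigma)$ computes the cohomology of $\cL$, and the
subcomplex indexed by $\sigma\supset\eta$ computes $H^*_c(U_\eta,\cL)$. The
latter equals the local cohomology $H^*_x(\cL)$ at any interior point $x$ of
$\eta$, because $U_\eta$ is a cone with apex $x$ (see \cite[\S3.7]{KS}).
\end{notation}

\section{Tropical cycles and the eigenwave}
\begin{dfn}
An {\it affine manifold with singularities} is a closed manifold $B$ of
dimension $n$ with a combinatorial triangulation $K$, a subcomplex $\Delta$ of
dimension at most $n-2$, and an atlas on $B_0=B\setminus\Delta$ with
transition functions in $\GL_n(\Z)\ltimes\Q^n$. We require that on the
interior of each $n$-simplex the affine functions with rational coefficients
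are just the rational linear combinations of the barycentric coordinates.
\end{dfn}
By a subdivision of $K$ we always mean one whose vertices have rational
barycentric coordinates. It satisfies the same conditions.

Let $\Aff$ be the local system of affine functions with rational coefficients
on $B_0$, let $\Omega=\Aff/\Q$ and let $\iota:B_0\to B$ be the inclusion. Put
$$F^k=\iota_*\W^k\Omega,\qquad G^k=\iota_*\W^k\Aff.$$
We write $F_k(\sigma)$ and $G_k(\sigma)$ for the duals of $F^k(\sigma)$ and
$G^k(\sigma)$. Simplicial chains with these coefficients give homology groups
$H_q(B,F_k)$ and $H_q(B,G_k)$. They are dual to the sheaf cohomology groups
and so are unchanged by subdivision.

An affine function on an $n$-simplex containing $\sigma$ can be restricted to
$\sigma$, and the result does not change when the function is continued across
a facet containing $\sigma$. So on the connected set
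$U_\sigma\setminus\Delta$ we have a surjection from $\Aff$ to the constant
system of affine functions on $\sigma$. Its kernel $I_\sigma$ is a local
system of rank $n-\dim\sigma$. In particular, for a vertex $v$ of $\sigma$ we
may contract with evaluation at $v$. The transposed operators
$$e_v:G_k(\sigma)\to G_{k+1}(\sigma),\qquad v\in\sigma,$$
anticommute and have square zero. Each $e_v$ commutes with the maps to faces
which contain $v$.

Evaluation at $v$ splits the sequence
$0\to\W^p\Omega\to\W^{p+1}\Aff\to\W^{p+1}\Omega\to0$ over
$U_v\setminus\Delta$, where the first map is the wedge product with the
constant function 1. Hence we have exact sequences
\begin{equation}\label{eq:ses}
0\longrightarrow F_{p+1}(\sigma)\longrightarrow G_{p+1}(\sigma)
\buildrel\pi\over\longrightarrow F_p(\sigma)\longrightarrow0,
\end{equation}
and the restriction of $e_v$ to $F_p(\sigma)\subset G_p(\sigma)$ is a section
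of $\pi$. The connecting map
$$\phi:H_q(B,F_p)\to H_{q-1}(B,F_{p+1})$$
is the {\it eigenwave}. Up to sign it is the transpose of contraction with the
radiance obstruction.

For an oriented simplex $\sigma=[v_0,\ldots,v_p]$ put
$e_\sigma=e_{v_0}\cdots e_{v_p}$, and let $1$ be the generator of
$G_0(\sigma)=\Q$. Then $\vol_\sigma=\pi(e_\sigma1)$ is the functional which
evaluates a $p$-form on $(v_1-v_0)\wedge\cdots\wedge(v_p-v_0)$, and
\begin{equation}\label{eq:vol}
e_\sigma1=e_v\vol_\sigma\qquad\hbox{for every }v\in\sigma.
\end{equation}
\begin{dfn}
A {\it tropical $p$-cycle} is a cycle with coefficients in $F_p$ of the form
$$Z=\sum w_\sigma\vol_\sigma[\sigma],\qquad w_\sigma\in\Q,$$
where $\sigma$ runs over the $p$-simplices of a subdivision of $K$.
\end{dfn}
Away from $\Delta$ the equation $\partial Z=0$ is the usual balancing
condition. Along $\Delta$ it is the balancing condition modulo the local
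monodromy.
\begin{lemma}\label{l:lift}
A chain $Z=\sum w_\sigma\vol_\sigma[\sigma]$ is a cycle if and only if
$\hat Z=\sum w_\sigma(e_\sigma1)[\sigma]$ is a cycle with coefficients in
$G_{p+1}$. In particular, $\phi[Z]=0$ for every tropical cycle $Z$.
\end{lemma}
\begin{proof}
Let $\tau$ be a $(p-1)$-simplex and $v\in\tau$. By (\ref{eq:vol}), the
coefficient of $\tau$ in $\partial\hat Z$ is obtained from its coefficient in
$\partial Z$ by applying $e_v$. But $e_v$ is injective on $F_p(\tau)$.
\end{proof}
\begin{dfn}
We say that $B$ {\it satisfies the Hodge conjecture in degree $p$} if every
class $\alpha\in H_p(B,F_p)$ with $\phi(\alpha)=0$ is the class of a tropical
$p$-cycle.
\end{dfn}

\section{Straightening of Chains}\label{s:straight}
In this section we isolate the algebra which we need. It is convenient to use
a setting which is preserved on passing to links. For a simplex $\sigma$, let
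$E(\sigma)$ be the exterior algebra on generators $e_v$, $v\in\sigma$, of
degree 1 and let $\m_\sigma$ be its augmentation ideal.
\begin{dfn}
An {\it exterior system} $M$ on a finite simplicial complex $L$ assigns to
each simplex $\sigma$, including the empty one, a finitely generated free
graded $E(\sigma)$-module $M(\sigma)$. To each inclusion $\tau\subset\sigma$
it assigns a graded $E(\tau)$-linear map $M(\sigma)\to M(\tau)$, compatibly
with composition.
\end{dfn}
Let $C(L,M)$ be the chain complex with coefficients in $M$. The subspaces
$e_\sigma M(\sigma)$ form a subcomplex $D(L,M)$, because $e_\sigma$ is
divisible by $e_\tau$ for $\tau\subset\sigma$. We write $\tilde C$ and
$\tilde D$ for the complexes augmented by $M(\emptyset)$ in degree $-1$, so
that $\tilde C/\tilde D=C/D$. All of these split according to the grading of
$M$, and we write $C(L,M)_k$, etc., for the part with coefficients of degree
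$k$.

For a simplex $\eta$ we define an exterior system $M/\eta$ on $\lk\eta$ by
$$(M/\eta)(\rho)=M(\eta\cup\rho)/\m_\eta M(\eta\cup\rho).$$
Note that $(M/\eta)/\zeta=M/(\eta\cup\zeta)$.

Complexes like $D$ occur in the theory of skeletal rigidity \cite{TW}. The
filtration in the following proof is the analogue of the weight filtration
behind the tropical Steenbrink sequence of \cite{IKMZ} and \cite{AP1}.
\begin{prop}\label{p:straight}
Fix $k\geq1$. Suppose that for each non-empty simplex $\eta$ the complex
$\tilde C(\lk\eta,M/\eta)_k$ has no homology in degrees at most $k-2$. Then
$(C/D)(L,M)_k$ has no homology in degrees at most $k-1$.
\end{prop}
\begin{proof}
We use induction on $\dim L$, the case of the empty complex being trivial. The
hypothesis is inherited by each of the systems $M/\eta$. So the exact sequence
$$H_{j+1}(C/D)\to H_j(\tilde D)\to H_j(\tilde C)$$
for the link shows that
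\begin{equation}\label{eq:link}
H_j\bigl(\tilde D(\lk\eta,M/\eta)_k\bigr)=0\qquad
\hbox{for $j\leq k-2$ and $\eta\neq\emptyset$.}
\end{equation}

Now filter $C=C(L,M)$ by
$$W_w=\bigoplus_\sigma\m_\sigma^{|\sigma|-w}M(\sigma),$$
where non-positive powers are the unit ideal. If $\tau$ is a facet of $\sigma$
then $\m_\sigma^j\subset\m_\tau^{j-1}E(\sigma)$, and so each $W_w$ is a
subcomplex. We have $W_0=D$, and $W_w=C$ for large $w$. Put
$\bar M(\sigma)=M(\sigma)/\m_\sigma M(\sigma)$. Since $M(\sigma)$ is free,
$$W_w/W_{w-1}=\bigoplus_{|\eta|=w}\ \bigoplus_{\rho\in\lk\eta}
e_\rho\bar M(\eta\cup\rho)\qquad\hbox{for }w\geq1,$$
where $\rho$ may be empty. Orient $\sigma=\eta\cup\rho$ by listing the
vertices of $\rho$ first, and consider the boundary of $e_\rho m$ for
$m\in M(\sigma)$. On a face which omits a vertex of $\eta$ its image is still
divisible by $e_\rho$, and so it lies in $W_{w-1}$. On the face which omits
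$v\in\rho$ its image is $\pm e_{\rho\setminus v}m'$, where $m'$ is the image
of $e_vm$. This belongs to the summand with the same $\eta$.

By freeness again, $e_\rho\bar M(\eta\cup\rho)$ can be identified with
$e_\rho(M/\eta)(\rho)$, and the formula just found is the differential of
$\tilde D(\lk\eta,M/\eta)$. Hence
$$H_q(W_w/W_{w-1})=\bigoplus_{|\eta|=w}
H_{q-w}\bigl(\tilde D(\lk\eta,M/\eta)\bigr),$$
compatibly with the grading of $M$. If $w\geq1$ and $q\leq k-1$ then the part
of degree $k$ vanishes by (\ref{eq:link}). The proposition follows.
\end{proof}

\section{Tame Singularities and Depth}\label{s:depth}
We now return to $B$. To apply the last section we need two conditions. The
first is very mild and the second is the essential one.
\begin{dfn}
We say that $B$ is {\it tame} if, for each simplex $\sigma$ of $K$, every
rational affine function on $\sigma$ is the restriction of a section of $\Aff$
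over $U_\sigma\setminus\Delta$. We say that $B$ satisfies the {\it depth
condition} if
$$H^q_x(F^k)=0\qquad\hbox{for all $x\in B$ and all $q<k$.}$$
\end{dfn}
Tameness is automatic for simplices not contained in $\Delta$, and it passes
to subdivisions.
\begin{lemma}\label{l:tame}
Let $B$ be tame. Then $G(\sigma)=\bigoplus_kG_k(\sigma)$, with
$G(\emptyset)=0$, is an exterior system on $K$. If $\eta$ has dimension
$d\geq0$ then
$$H_j\bigl(\tilde C(\lk\eta,G/\eta)_k\bigr)^*\cong
H_c^{j+d+1}(U_\eta,\iota_*\W^kI_\eta),$$
and $\iota_*\W^kI_\eta$ is a direct summand of $F^{k+d}$ over $U_\eta$.
\end{lemma}
\begin{proof}
Choose sections $f_v$, $v\in\eta$, of $\Aff$ over $U_\eta\setminus\Delta$
which restrict to the barycentric coordinates of $\eta$. After altering one of
them we may assume that $\sum f_v=1$. Then over $U_\eta\setminus\Delta$ we
have
$$\Aff=I_\eta\oplus\bigoplus_{v\in\eta}\Q f_v
\qquad\hbox{and}\qquad\Omega\cong I_\eta\oplus\Q^d.$$
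The second splitting gives the last assertion. The first shows that for each
$\sigma\supset\eta$,
$$\bigoplus_kG^k(\sigma)=\W(f_v:v\in\eta)\otimes
\Gamma(U_\sigma\setminus\Delta,\W I_\eta),$$
and that contraction with the vertices of $\eta$ acts on the first factor
only. So the dual $G(\sigma)$ is free over $E(\eta)$, and
$G(\sigma)/\m_\eta G(\sigma)$ is dual to the second factor. Taking
$\sigma=\eta$ shows that $G$ is an exterior system. Letting $\sigma$ vary
identifies the dual of $\tilde C(\lk\eta,G/\eta)_k$ with the complex which
computes $H^*_c(U_\eta,\iota_*\W^kI_\eta)$, shifted by $d+1$.
\end{proof}
\begin{thm}\label{t:depth}
Let $B$ be tame. Suppose either that $B$ satisfies the depth condition or that
$p\in\{0,1,n-1,n\}$. Then $(C/D)(K,G)_{p+1}$ has no homology in degrees at
most $p$, and every class in $H_p(B,G_{p+1})$ is represented by $\hat Z$ for
some tropical cycle $Z$ on the triangulation $K$. In particular, $B$ satisfies
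the Hodge conjecture in degree $p$.
\end{thm}
\begin{proof}
Put $k=p+1$. By Lemma~\ref{l:tame}, the hypothesis of
Proposition~\ref{p:straight} reads
\begin{equation}\label{eq:need}
H^q_c(U_\eta,\iota_*\W^kI_\eta)=0\qquad\hbox{for }q<k+d,
\end{equation}
where $d=\dim\eta$. This group is a summand of $H^q_x(F^{k+d})$ for $x$ in the
interior of $\eta$, and so (\ref{eq:need}) follows from the depth condition.

We check that (\ref{eq:need}) always holds for the listed values of $p$. Since
$I_\eta$ has rank $n-d$ we may assume that $k\leq n-d$, which disposes of
$p=n$. There are no cochains in degrees $q<d$. A cocycle of degree $d$ is a
section of a local system over the connected set $U_\eta\setminus\Delta$ which
vanishes on a non-empty open subset, and so it is zero. This deals with $k=1$.
A cocycle of degree $d+1$ is a section over
$U_\eta\setminus(\Delta\cup\eta)$. If $k=2$ then $\eta$ has codimension at
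least 2, so the section extends to $U_\eta\setminus\Delta$ and the cocycle is
a coboundary. Finally, if $k=n$ then $\eta$ is a vertex and
$\W^nI_\eta\cong\W^n\Omega$ is the orientation sheaf. Its direct image is
constant on $U_\eta\cong\R^n$, and (\ref{eq:need}) holds again.

The first assertion now follows from Proposition~\ref{p:straight}. It implies
that each class in $H_p(B,G_{p+1})$ is represented by a cycle of
$D(K,G)_{p+1}$. On a $p$-simplex $\sigma$ the coefficient of such a cycle lies
in $e_\sigma G_0(\sigma)=\Q\,e_\sigma1$. So by Lemma~\ref{l:lift} the cycle is
$\hat Z$ for a tropical cycle $Z$. Lastly, (\ref{eq:ses}) shows that the
kernel of $\phi$ in $H_p(B,F_p)$ is the image of $H_p(B,G_{p+1})$.
\end{proof}
\begin{cor}\label{c:three}
A tame affine manifold with singularities of dimension at most $3$ satisfies
the Hodge conjecture in all degrees.
\end{cor}

\section{Simple Singularities}\label{s:simple}
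We first recall what we need from \cite[\S1]{GS1}. There $B$ comes with a
toric polyhedral decomposition $\cP$ into lattice polytopes, which we take to
be embedded. Let $K$ be the barycentric subdivision of $\cP$. We may take
$\Delta$ to be the union of those simplices of $K$ which contain neither a
vertex of $\cP$ nor the barycentre of a maximal cell.

For a cell $\tau$, let $T$ be its tangent space and $N$ its conormal space.
The fan structure along $\tau$ is an affine submersion from the open star of
$\tau$ in $\cP$ to $N_\R^*$. It contracts $\tau$ to $0$, and the images of the
cells $\beta\supset\tau$ span the cones of a complete fan $\Sigma_\tau$. Let
$b$ be the barycentre of $\tau$. Over $U_b\setminus\Delta$ we have an
extension of constant systems
\begin{equation}\label{eq:ext}
0\to N\to\Omega\to T^*\to0.
\end{equation}
The $(n-2)$-simplices of $\Delta$ through $b$ are flags of cells which run
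from an edge $\omega\subset\tau$ to an $(n-1)$-cell $\rho\supset\tau$. The
monodromy of $\Omega$ around such a simplex is
$$m\mapsto m\pm\kappa_{\omega\rho}\langle m,d_\omega\rangle\check d_\rho,$$
where $d_\omega\in T$ is tangent to $\omega$, $\check d_\rho\in N$ is conormal
to $\rho$ and $\kappa_{\omega\rho}$ is an integer.

If the singularities are {\it simple} \cite[Definition 1.60]{GS1} then for
each $\tau$ there are lattice simplices $P_1,\ldots,P_r\subset T_\R$ and
$P'_1,\ldots,P'_r\subset N_\R$, with $r\geq0$, which have the following
properties. These are the only consequences of simplicity which we use.
\begin{enumerate}
\item The tangent spaces $A_i$ of the $P_i$ are independent in $T$, and the
tangent spaces $A'_i$ of the $P'_i$ are independent in $N$.
\item The normal fan of $\tau$ refines the normal fan of each $P_i$, and
$\Sigma_\tau$ refines the normal fan of each $P'_i$.
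\item We have $\kappa_{\omega\rho}\neq0$ if and only if, for some $i$, the
normal cone of $\omega$ lies in a wall of the normal fan of $P_i$ and the cone
of $\rho$ lies in a wall of the normal fan of $P'_i$.
\end{enumerate}

\begin{lemma}\label{l:gstame}
Any $B$ with a toric polyhedral decomposition is tame, whether or not its
singularities are simple.
\end{lemma}
\begin{proof}
Let $\sigma$ be the simplex of a flag $\tau_0\subset\cdots\subset\tau_d$. The
fan structure along $\tau_0$ is defined on $U_\sigma$. It sends the first
vertex of $\sigma$ to $0$ and the others to interior points of a strictly
increasing chain of non-zero cones. These points are linearly independent, and
so $\sigma$ is embedded by single-valued affine functions.
\end{proof}
The depth condition will be reduced to a calculation for one pair of
simplices. Let $P$ be a rational simplex of full dimension $a$ in $A_\R$. For
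$u\in A^*_\R$, let $A_u$ be the tangent space of the face of $P$ on which $u$
is least. Let $P'\subset A'_\R$, $a'$ and $A'_{u'}$ be a second set of such
data. Define a subsheaf $\cE=\bigoplus\cE^k$ of the constant sheaf
$\W(A^*\oplus A')$ on $A_\R^*\times A'^*_\R$ as follows. Its stalk at $(u,u')$
is the common kernel of the operators
$$\theta\mapsto d'\wedge i_d\theta,\qquad d\in A_u,\quad d'\in A'_{u'},$$
where $i_d$ denotes contraction.
\begin{lemma}\label{l:model}
We have $H^q_x(\cE^k)=0$ for all $x$ and all $q<k$.
\end{lemma}
\begin{proof}
Let $\cA$ be the subsheaf of the constant sheaf $\W A^*$ on $A^*_\R$ whose
stalk at $u$ is the common kernel $\W(A_u^\perp)$ of the contractions with
$A_u$. Now $A_u^\perp$ is spanned by the cone of the normal fan of $P$ which
has $u$ in its relative interior. This fan is simplicial, so $\W(A_u^\perp)$
has a basis indexed by the faces of that cone, given by the wedge products of
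their rays. Hence
$$\cA\cong\bigoplus_\gamma\Q_{V_\gamma},$$
where $\gamma$ runs over the cones of the fan and $\Q_{V_\gamma}$ is the
constant sheaf on the open star $V_\gamma$ of $\gamma$, extended by zero. The
intersection of $V_\gamma$ with a small ball about $u$ is either empty or
star-shaped about $u+\epsilon g$, where $g$ is an interior point of $\gamma$.
Its cohomology with compact supports is $H^*_u(\Q_{V_\gamma})$. Therefore the
local cohomology of $\cA$ is everywhere concentrated in degree $a$.

Let $\cA'\subset\W A'$ be the sheaf on $A'^*_\R$ whose stalk at $u'$ is the
common kernel of the wedge products with $A'_{u'}$. Contraction into a volume
form identifies this stalk with $\W(A'^\perp_{u'})$. So the local cohomology
of $\cA'$ is concentrated in degree $a'$.

The kernel of a tensor product $f\otimes f'$ of linear maps on $V$ and $V'$ is
$\ker f\otimes V'+V\otimes\ker f'$. Applying this to the stalks gives an exact
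sequence
$$0\to\cA\boxtimes\cA'\to(\cA\boxtimes\W A')\oplus(\W A^*\boxtimes\cA')
\to\cE\to0.$$
By the K\"unneth formula, the first two terms have local cohomology only in
degree $a+a'$. Thus $H^q_x(\cE)=0$ for $q<a+a'-1$, which proves the lemma for
$k<a+a'$. For $k=a+a'$ the sheaf $\cE^k$ is constant and the claim is clear.
\end{proof}
\begin{thm}\label{t:simple}
Let $B$ be a closed integral affine manifold with simple singularities. Then
$B$ satisfies the depth condition. Consequently, for every $p$, a class
$\alpha\in H_p(B,F_p)$ is the class of a tropical cycle if and only if
$\phi(\alpha)=0$. The cycle can be chosen on the barycentric subdivision of
$\cP$.
\end{thm}
\begin{proof}
By Lemma~\ref{l:gstame} and Theorem~\ref{t:depth}, it suffices to verify the
depth condition on the star $U_b$ of the barycentre of each cell $\tau$.

The link of $b$ is the join of the flag complex of the proper faces of $\tau$
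with the flag complex of the cells which properly contain $\tau$. These are
also the flag complexes of the non-zero cones of the normal fan of $\tau$ and
of $\Sigma_\tau$. We obtain a homeomorphism
$$U_b\cong T^*_\R\times N^*_\R.$$
If a flag through $\tau$ has least cell $\mu$ and greatest cell $\beta$, then
its open simplex goes to points $(u,u')$ with $u$ interior to the normal cone
of $\mu$ and $u'$ interior to the cone of $\beta$.

The local fundamental group of $B_0$ at such a point is generated by loops
around the $(n-2)$-simplices of $\Delta$ which pass through it. So the stalk
of $\bigoplus F^k$ is the common kernel of the operators
\begin{equation}\label{eq:ops}
\theta\mapsto\check d_\rho\wedge i_{d_\omega}\theta,\qquad
\omega\subset\mu,\quad\rho\supset\beta,\quad\kappa_{\omega\rho}\neq0.
\end{equation}
The sequence (\ref{eq:ext}) filters $F^k$ by the number of factors in $N$, and
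the associated graded sheaf is a subsheaf of the constant sheaf
$\W^k(T^*\oplus N)$. For any splitting of a fibre of (\ref{eq:ext}), the
operators (\ref{eq:ops}) are homogeneous of bidegree $(-1,1)$, and so their
common kernel is bigraded. Hence the stalk of the graded sheaf is the common
kernel of the same operators on $\W^k(T^*\oplus N)$. By (2) and (3), these
operators span the same space as the operators $d'\wedge i_d$ with
$d\in(A_i)_u$ and $d'\in(A'_i)_{u'}$, for $1\leq i\leq r$.

By (1) we can write $T=A_0\oplus A_1\oplus\cdots\oplus A_r$ and
$N=A'_0\oplus A'_1\oplus\cdots\oplus A'_r$. Then $U_b$ is the product of the
spaces $A^*_{i,\R}\times A'^*_{i,\R}$, and $\W(T^*\oplus N)$ is the tensor
product of the algebras $\W(A_i^*\oplus A'_i)$. The operators with index $i$
act only on the $i$th tensor factor and depend only on the $i$th coordinate of
the point. It follows that the graded sheaf of $F^k$ is
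$$\bigoplus_{k_0+\cdots+k_r=k}
\cE_0^{k_0}\boxtimes\cE_1^{k_1}\boxtimes\cdots\boxtimes\cE_r^{k_r}.$$
Here $\cE_i$ is the sheaf of Lemma~\ref{l:model} for the pair $(P_i,P'_i)$
when $i\geq1$, and $\cE_0$ is the constant sheaf $\W(A_0^*\oplus A'_0)$. Each
$\cE_i^{k_i}$ has no local cohomology in degrees less than $k_i$. For $i=0$
this is because the sheaf is zero unless $k_0\leq\dim A_0+\dim A'_0$. The
K\"unneth formula now shows that the graded sheaf has no local cohomology in
degrees less than $k$, and the same then holds for $F^k$.
\end{proof}
\begin{remark}
We did not use the fact that the simplices $P_i$ and $P'_i$ are elementary.
The proof works for any polytopes with properties (1)--(3) whose normal fans
are simplicial. For example, they may be parallelograms.
\end{remark}

\section{Examples}
\begin{example}\label{e:k3}
Let $B$ be a sphere with 24 focus-focus points, the limit of a K3 surface. At
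such a point $F_1$ is the tangent space modulo the invariant line. So a
tropical curve in our sense is the familiar object: a balanced graph which may
have legs ending at the singular points in the invariant direction. The space
$H_1(B,F_1)$ has dimension 20 and the classes of tropical curves form the
hyperplane $\ker\phi$.
\end{example}
\begin{example}
Let $B$ be a rational homology 3-sphere with a toric polyhedral decomposition
and no non-zero parallel 2-form on $B_0$. Then $H_0(B,F_2)=0$ and
$H_1(B,F_3)=H_1(B,\Q)=0$. By Corollary~\ref{c:three}, every class in
$H_1(B,F_1)$ or $H_2(B,F_2)$ is the class of a tropical cycle, however bad the
singularities are.
\end{example}
The first case which Theorem~\ref{t:depth} does not cover unconditionally is
$n=4$ and $p=2$. Here the conjecture can really fail.
\begin{thm}\label{t:counter}
There is a tame affine manifold with singularities of dimension $4$ which does
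not satisfy the Hodge conjecture in degree $2$.
\end{thm}
The obstruction is given by the following lemma. For a vertex $x$ of $K$, let
$K^\times$ be the subcomplex of simplices which do not contain $x$.
\begin{lemma}\label{l:puncture}
Let $a$ be a $p$-cycle on $K^\times$ with coefficients in $F_p$. If $a$ is
homologous in $K$ to a tropical cycle on $K$, then $\phi[a]$ vanishes already
in $H_{p-1}(K^\times,F_{p+1})$.
\end{lemma}
\begin{proof}
Write the tropical cycle as $Z=a+\partial c$. Choose lifts $\hat a$ and
$\hat c$ with coefficients in $G_{p+1}$, with $\hat a$ supported on
$K^\times$. Then $\partial\hat a$ represents $\phi[a]$. The chain
$u=\hat Z-\hat a-\partial\hat c$ has coefficients in $F_{p+1}$, and
$\partial u=-\partial\hat a$.

On the simplices which contain $x$, the operator $1-e_x\pi$ retracts $G_{p+1}$
onto $F_{p+1}$. It is a chain map modulo $K^\times$, and it kills $\hat Z$ by
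(\ref{eq:vol}). Let $c'$ be the result of applying it to the part of $\hat c$
on these simplices. Then $u\equiv-\partial c'$ modulo $K^\times$. So
$u+\partial c'$ is a chain on $K^\times$ with coefficients in $F_{p+1}$ whose
boundary is $-\partial\hat a$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{t:counter}]
Let $B=\R^4/\Z^4$ with coordinates $(z,y,s,t)$, and let $x$ be the origin. Put
$h(s,t)=(\|s\|+\|t\|)/4$, where $\|\cdot\|$ is the distance to the nearest
integer. Consider the two slits
$$S=\{y=0,\ |z|<h(s,t)\}\qquad\hbox{and}\qquad
S'=\{y=\tfrac12,\ |z|<\tfrac14\},$$
and let $\Delta=\{y=0,\ |z|=h\}\cup\{y=\frac12,\ |z|=\frac14\}$. Thus $\Delta$
consists of four tori, two of which touch at $x$. Away from the closed slits
we use the standard charts. Near $S$ and $S'$ we use the coordinates
$(z+g(y),y,s,t)$, where
$$g(y)=\min\bigl(\max(y,0),\tfrac12\bigr)\qquad
\hbox{for }-\tfrac14<y<\tfrac34.$$
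Take any rational triangulation for which the polyhedra mentioned in this
proof are subcomplexes. The functions $y$, $s$ and $t$ are locally
single-valued and embed each simplex of $\Delta$, so $B$ is tame.

The vector fields $\partial_z$, $\partial_s$ and $\partial_t$ are parallel on
$B_0$. Along the edge of $S$ the logarithm of the monodromy acts on $\W\Aff$
by $\theta\mapsto\pm y\wedge i_{\partial_z}\theta$. So an invariant $\theta$
vanishes on any wedge product of $\partial_z$ with functionals on $\Aff$ which
annihilate $y$. In particular, $\partial_z\wedge\partial_s$ and
$\xi=\partial_z\wedge\partial_s\wedge\partial_t$ are zero as coefficients
along the edge of $S$. Hence the cylinder
$\Sigma=\{y=0,\ s=\frac12,\ |z|\leq h\}$ gives a cycle
$$a=(\partial_z\wedge\partial_s)[\Sigma]$$
with coefficients in $F_2$, and this cycle avoids $x$.

To compute $\phi[a]$, cut $\Sigma$ along the segment $J=\Sigma\cap\{t=0\}$.
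Affine functions restrict on $\{y=0\}$ to ordinary affine functions of
$(z,s,t)$. So on the cut cylinder we can evaluate them at the point
$(0,\frac12,0)$. The wedge product of this evaluation with
$\partial_z\wedge\partial_s$ lifts the coefficient of $a$ to $G_3$, and it is
still zero along the edge of $S$. The evaluations on the two sides of the cut
differ by $\partial_t$. Therefore $\phi[a]$ is represented by $\pm\gamma$,
where $\gamma=\xi[J]$.

In $B$ the cycle $\gamma$ bounds the triangle
$\{y=t=0,\ 0\leq s\leq\frac12,\ |z|\leq h\}$ with coefficient $\xi$, since the
other two sides lie on the edge of $S$. So $\phi[a]=0$ in $H_1(B,F_3)$.

On the other hand, $H=\{z=0\}\setminus\{x\}$ is a closed co-oriented
hypersurface of $B\setminus\{x\}$ which misses $\Delta$. It meets $\{y=0\}$
inside $S$ and $\{y=\frac12\}$ inside $S'$. So the form
$d(z+g(y))\wedge ds\wedge dt$ is single-valued and parallel near $H$. Its
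product with the Thom class of $H$ is a class in $H^1(B\setminus\{x\},F^3)$.
Since $J$ crosses $H$ once, this class takes the value $\pm1$ on $\gamma$.
Hence $\gamma$ is not a boundary in $K^\times$, for any subdivision $K$. By
Lemma~\ref{l:puncture}, $[a]$ is not the class of a tropical cycle.
\end{proof}

\section{Two Applications}\label{s:applics}
In this section $B$ is tame and satisfies the depth condition. For example,
$B$ may have simple singularities, with $K$ any subdivision of the barycentric
subdivision of $\cP$.

Our first application concerns the refined class
$[\hat Z]\in H_p(B,G_{p+1})$ of a tropical cycle. If $[Z]=0$ then, by
(\ref{eq:ses}), this class lies in
$$J_p(B)=H_p(B,F_{p+1})/\phi H_{p+1}(B,F_p).$$
It is a rational Abel-Jacobi invariant of $Z$ (compare \cite{MZ}).
\begin{thm}
For any tropical cycle $Z'$ on any subdivision of $K$ there is a tropical
cycle $Z$ on $K$ itself with the same refined class. Moreover, every element
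of $J_p(B)$ is the invariant of a homologically trivial tropical cycle on $K$.
\end{thm}
\begin{proof}
Apply Theorem~\ref{t:depth} to $[\hat Z']$ and to the elements of
$J_p(B)\subset H_p(B,G_{p+1})$.
\end{proof}
For the second application we count the solutions of the balancing equations.
Let $Z_p(K)$ be the space of tropical $p$-cycles on $K$ and put
$$\nu_j(\sigma)=\dim\Gamma(U_\sigma\setminus\Delta,\W^jI_\sigma).$$
This is $\binom{n-\dim\sigma}{j}$ unless $\sigma\subset\Delta$.
\begin{thm}\label{t:count}
We have
$$\dim Z_p(K)=\sum_{q=0}^p(-1)^{p-q}\sum_{\dim\sigma=q}\nu_{p-q}(\sigma)
-\sum_{q=0}^{p-1}(-1)^{p-q}\dim H_q(B,G_{p+1}).$$
\end{thm}
\begin{proof}
The complex $D(K,G)_{p+1}$ lives in degrees $0,\ldots,p$. By the proof of
Lemma~\ref{l:tame}, a $q$-simplex $\sigma$ contributes a space of dimension
$\nu_{p-q}(\sigma)$. The top homology is $Z_p(K)$ by Lemma~\ref{l:lift}. For
$q<p$ the homology is $H_q(B,G_{p+1})$ by Theorem~\ref{t:depth}. Now take
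Euler characteristics.
\end{proof}
For instance, suppose that the sphere of Example~\ref{e:k3} is triangulated
with $f$ vertices, and hence $3f-6$ edges. We have $H_0(B,G_2)=0$, and $\nu_1$
drops from 2 to 1 at the 24 singular points. So
$$\dim Z_1(K)=(3f-6)-(2f-24)=f+18.$$
The divisors of piecewise linear functions account for $f-1$ dimensions, and
the kernel of $\phi$ accounts for the other 19.

\section{Discussion}
Theorem~\ref{t:simple} shows that, on the base of a simple toric degeneration,
the eigenwave is the only obstruction to representing a rational class by a
tropical cycle. It says nothing about whether these cycles lift to algebraic
cycles on the general fibre, and the weights which it produces may be
negative.

There are two directions in which our argument does not go. It uses a
triangulation with rational vertices, and so it does not apply when the
translations in the atlas are arbitrary real numbers. It also uses rational
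coefficients, since the simplices of $K$ need not be unimodular.
\begin{conjecture}
Theorem~\ref{t:simple} remains true for polarised affine manifolds with simple
singularities and real translations, if tropical cycles are allowed to be
arbitrary polyhedra with rational slopes.
\end{conjecture}
\begin{problem}
Suppose that the monodromy simplices satisfy the unimodularity hypothesis of
\cite{GS2}. Decide whether every integral class in the kernel of $\phi$ is the
class of a tropical cycle with integer weights.
\end{problem}
Finally, the failure in Theorem~\ref{t:counter} is caused by a class in
$H^1(B\setminus\{x\},F^3)$ which does not extend over $x$. This suggests that
for worse singularities the sheaves $F^k$ should be replaced by truncations of
the derived direct images, as in intersection cohomology. It would be
interesting to know which truncation gives the right form of the conjecture.

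\end{document}
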